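\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ls}{\lesssim}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\dv}{div}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{mainthm}[thm]{Main Theorem}
\numberwithin{equation}{section}

\begin{document}
\title{Large-data relaxation to a planar interface in the\\ Cahn-Hilliard-Navier-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the planar interface of the Cahn-Hilliard-Navier-Stokes system on $\R^3$ attracts every Leray-type weak solution that starts from an integrable, finite-energy perturbation, however large. The energy gap is $O(t^{-3/2})$, and this exponent is optimal. For perturbations with a finite first moment we find the exact asymptotics: the interface approaches an explicit damped capillary wave, and the energy gap is $(cM^2+o(1))\,t^{-16/7}$, where $M$ is the excess mass and $c$ is explicit. The proof rests on relations among distance, energy, and dissipation.

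\medskip\noindent\emph{Mathematics Subject Classification:} Primary 35B40; Secondary 35Q35, 76D45.

\noindent\emph{Keywords:} Model H; planar front; relaxation rates; capillary waves.
\end{abstract}

\section{Introduction}
The Cahn-Hilliard-Navier-Stokes system, or Model H \cite{HH,GPV}, is the standard diffuse-interface description of two incompressible fluids with surface tension. Its simplest two-phase equilibrium is the flat interface. On the whole space this equilibrium has no spectral gap, and inertia turns its long-wave perturbations into weakly damped oscillations. We ask whether it is stable and how fast it is approached.

On $\R^3$, with viscosity $\nu>0$ and mobility $m>0$, the velocity $u$ and the order parameter $\phi$ solve
\begin{equation}\label{H}
\begin{cases}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=\mu\nabla\phi,\qquad \dv u=0,\\
\partial_t\phi+u\cdot\nabla\phi=m\Delta\mu,\qquad \mu=-\Delta\phi+W'(\phi),
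\end{cases}
\end{equation}
where $W(\phi)=\frac14(1-\phi^2)^2$. We write $x=(y,z)\in\R^2\times\R$. Subscripts $y$ and $z$ always denote components of vectors. The planar interface is given by $u=0$ and $\phi=v(z)$, with profile and surface tension
\[
v(z):=\tanh(z/\sqrt2),\qquad \sigma:=\int_\R v'^2\,dz=\frac{2\sqrt2}3 .
\]
The profile solves $v'=S(v)$ for $S(\phi):=(1-\phi^2)/\sqrt2$. We set
\[
\psi:=\phi-v,\qquad q:=\nabla\phi-S(\phi)e_z .
\]
Since $S^2=2W$, completing the square shows that the excess interfacial energy is
\[
F:=\int_{\R^2}\Big(\int_\R\tfrac12|\nabla\phi|^2+W(\phi)\,dz-\sigma\Big)dy=\frac12\int_{\R^3}|q|^2\,dx .
\]
We monitor the squared distance, the energy gap, and the dissipation:
\[
H:=\int_{\R^3}\psi^2\,dx,\qquad E:=\frac12\int_{\R^3}|u|^2\,dx+F,\qquad D:=\int_{\R^3}\nu|\nabla u|^2+m|\nabla\mu|^2\,dx .
\]

\begin{rem}[Scales]
Without the fluid, a ripple of wave number $k$ decays at the rate $|k|^3$. With the fluid, it oscillates with frequency close to $c_0|k|^{3/2}$, and a viscous boundary layer damps it at the rate $\gamma|k|^{7/4}$, where
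\[
c_0:=(\sigma/2)^{1/2},\qquad\gamma:=(\nu c_0/8)^{1/2}.
\]
The length scale of the interface is therefore $t^{4/7}$. It exceeds both the Cahn-Hilliard scale $t^{1/3}$ and the diffusive scale $t^{1/2}$ of the bulk.
\end{rem}

A \emph{weak solution} is a distributional solution of \eqref{H} such that $(u,\psi)$ is weakly continuous from $[0,\infty)$ to $L^2\times H^1$, both $u$ and $\mu$ belong to $L^2_{loc}([0,\infty);H^1)$, and
\begin{equation}\label{EI}
E(t)+\int_s^tD\,dt'\le E(s)\qquad\text{for $s=0$ and almost every $s>0$, and all $t\ge s$.}
\end{equation}
Weak solutions exist for all divergence-free $u_0\in L^2$ and all $\psi_0\in H^1$; see Proposition~\ref{p:ex}. We assume neither uniqueness nor further regularity.

\begin{notation}
The relation $A\ls B$ means $A\le CB$, where $C$ depends only on $\nu$, $m$, and bounds for the norms of the data that are assumed finite. We write $A\sim B$ if also $B\ls A$. Unlabelled norms of functions are $L^2$ norms over all their spatial variables. The norm in $L^2(\R,dz)$ is $\norm\cdot_z$.
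\end{notation}

\begin{mainthm}\label{t:main}
Let $(u,\phi)$ be a weak solution of \eqref{H} with $u_0\in L^2\cap L^1$ and $\psi_0\in H^1\cap L^1$.

(i) For all $t\ge0$,
\begin{equation}\label{rate1}
E(t)\ls(1+t)^{-3/2},\qquad H(t)\ls(1+t)^{-4/7}.
\end{equation}

(ii) Suppose in addition that $|x|u_0,\,|x|\psi_0\in L^1$, and let $M:=\int\psi_0\,dx$. Then $E(t)\ls(1+t)^{-16/7}$ and
\begin{equation}\label{rate2}
\lim_{t\to\infty}(2\gamma t)^{16/7}E(t)=\frac{\sigma\,\Gamma(16/7)}{28\pi}M^2,\qquad
\lim_{t\to\infty}(2\gamma t)^{8/7}H(t)=\frac{\sigma\,\Gamma(8/7)}{28\pi}M^2 .
\end{equation}
Moreover,
\begin{equation}\label{profile}
\norm{\phi(t)-v(z-h_\infty(y,t))}=o(t^{-4/7}),
\end{equation}
where $h_\infty$ is the capillary wave defined by
\[
\int_{\R^2}h_\infty(y,t)e^{-ik\cdot y}\,dy=-\frac M2\,e^{-\gamma t|k|^{7/4}}\cos\big(t(c_0|k|^{3/2}-\gamma|k|^{7/4})\big).
\]
\end{mainthm}

\begin{rem}
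There is no smallness assumption. The initial state may contain droplets, overhangs, and large velocities. The asymptotics depend on it only through $M$, and they do not depend on the mobility $m$. The proof uses that the interface is two-dimensional, and we make no claim for the system on $\R^2$.
\end{rem}

The argument has three parts. An algebraic inequality, valid at any energy, bounds $E$ by the dissipation, the chemical potential, and the energy of long waves. Long waves are compared by duality with a linear sharp-interface flow, and this also controls $H$. Finally, control of $H$ makes the chemical potential decay. Each pass through these estimates improves the decay exponent of $E$ by a fixed amount until the linear rate is reached.

\subsection{Optimality}
The rates in (ii) are exact whenever $M\ne0$. For merely integrable data, the exponent $3/2$ in \eqref{rate1} cannot be increased. The reason is that a horizontal velocity field evolves to leading order by the heat equation; we give the proof in Remark~\ref{r:opt}. We do not claim that the bound on $H$ in (i) is optimal.

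\subsection{Previous results}
To our knowledge, nonlinear stability of the planar interface for \eqref{H} on the whole space was open even for small data. On bounded domains, existence and long-time behavior are studied in \cite{A,GG,AGG}, among many other works. The whole-space results in \cite{St,Z} concern perturbations of a pure phase.

More is known without the fluid. For the Cahn-Hilliard equation, stability of planar fronts under small perturbations, with the length scale $t^{1/3}$, is due to Korvola, Kupiainen, and Taskinen \cite{KKT} and Howard \cite{Ho}. See \cite{DGS} for an energy approach and \cite{KS} for recent work on the line. Otto and Westdickenberg \cite{OW} introduced the strategy of deriving relaxation rates for a nonconvex energy from algebraic and differential relations among distance, energy, and dissipation. Chugreeva, Otto, and Westdickenberg \cite{COW} carried it over to the Mullins-Sekerka flow. We use this strategy, and also their device of replacing a test function by its trace on the flat interface and bounding the error through the height.

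The closest large-data result is that of Otto, Schubert, and Westdickenberg \cite{OSW}. They obtain the optimal rate $E\ls t^{-4/3}$ for the Mullins-Sekerka flow in $\R^3$, under a regularity hypothesis on the weak solution. From them we take the idea of testing against the linearized flow before the solution is close to equilibrium. These works treat gradient flows and use a differential inequality for $D$. System \eqref{H} is not a gradient flow, and no such inequality is at hand for its weak solutions.

The separation of low and high frequencies goes back to Schonbek \cite{Sc} and Wiegner \cite{W}. The boundary-layer damping of interfacial waves is classical \cite{Ha,P}. Saito \cite{Sa} proves decay for the linearized sharp-interface problem with gravity, by a contour decomposition like the one in our Appendix~\ref{S:lin}.

\subsection{Organization}
Section~\ref{S:pre} records some identities and the linear estimates. Section~\ref{S:alg} treats a single time slice and Section~\ref{S:diff} the evolution. The iteration is carried out in Section~\ref{S:proof}. The appendices prove the linear estimates and the existence of weak solutions.

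\section{Preliminaries}\label{S:pre}
We abbreviate $S=S(\phi)$ and let $\Phi$ be a primitive of the function $S$. From $W'=SS'$ we get
\begin{align}
\mu&=-\dv q+\sqrt2\,\phi\,q_z,\label{mu}\\
\mu\nabla\phi&=-\dv(q\otimes q)-\dv(Sq)\,e_z+\tfrac12\nabla|q|^2,\label{force}\\
\partial_t\psi&=m\Delta\mu-\dv(\psi u)-u_zv'.\label{psi}
\end{align}
For \eqref{force}, insert $\nabla\phi\otimes\nabla\phi=q\otimes q+Sq\otimes e_z+e_z\otimes\nabla\Phi(\phi)$ into the identity $\mu\nabla\phi=\nabla(\frac12|\nabla\phi|^2+W)-\dv(\nabla\phi\otimes\nabla\phi)$.

A hat denotes the Fourier transform $\int e^{-ik\cdot y}\cdot\,dy$ in $y$ alone. In scalar expressions $k$ stands for $|k|$. The projection onto $\{|k|\le K\}$ is $P_K$. We write $O_p(A)$ for a function of $y$ with $L^p$ norm $\ls A$, and $[A]_p$ for a function of $k$ with $L^p$ norm $\ls A$. Thus $O_2(A)$ transforms into $[A]_2$, and $O_1(A)$ into $[A]_\infty$. A divergence-free field satisfies $\partial_z\hat u_z=-ik\cdot\hat u_y$, so that
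\begin{equation}\label{trace}
|\hat u_z(k,0)|\ls k^{1/2}\norm{\hat u}_z,\qquad|\hat u_z(k,z)-\hat u_z(k,0)|\le k|z|^{1/2}\norm{\hat u}_z .
\end{equation}

Our reference evolution is the linearized sharp-interface problem for $Y=(w,\vartheta)$:
\begin{equation}\label{lin}
\partial_tw-\nu\Delta w+\nabla p=\sigma\Delta_y\vartheta\;\delta_{\{z=0\}}e_z,\qquad\dv w=0,\qquad\partial_t\vartheta=w_z(\cdot,0).
\end{equation}
We use it only for bounded $k$, with the norms
\[
\norm Y^2:=\norm w^2+\sigma\norm{\nabla\vartheta}^2,\qquad|\hat Y|^2:=\norm{\hat w}_z^2+\sigma k^2|\hat\vartheta|^2 .
\]
By \eqref{trace} the coupling is a bounded skew perturbation of the Stokes operator. Hence \eqref{lin} generates an analytic semigroup $U(t)$ that commutes with $P_K$, and $\frac d{dt}\norm Y^2=-2\nu\norm{\nabla w}^2$. The following estimates are proved in Appendix~\ref{S:lin}.

\begin{lemma}\label{l:lin}
There exist $k_0\in(0,1]$ and $c>0$ such that the following holds for $0<k\le k_0$. With $G(k,t):=(1+tk^{7/4})^{-2}$, the solution $Y=U(t)Y_0$ satisfies
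\begin{align*}
k|\hat\vartheta|+k^{-1/2}|\hat w_z(k,0)|&\ls G|\hat Y_0|,\\
\sup_z|\hat w|&\ls k^{1/2}G|\hat Y_0|+t^{-1/4}e^{-ctk^2}\norm{\hat w_0}_z,\\
\sup_z|\partial_z\hat w|&\ls k^{5/4}G|\hat Y_0|+t^{-3/4}e^{-ctk^2}\norm{\hat w_0}_z,\\
\sup_z|\partial_t\hat w|&\ls k^{2}G|\hat Y_0|+t^{-5/4}e^{-ctk^2}\norm{\hat w_0}_z .
\end{align*}
If $w_0=0$, then $|\hat Y|\ls G|\hat Y_0|$. In this case, as $t\to\infty$ with $tk^{7/4}$ in a compact subset of $(0,\infty)$,
\[
|\hat Y|=\big(e^{-\gamma tk^{7/4}}+o(1)\big)|\hat Y_0|,\qquad
\hat\vartheta=\Big(e^{-\gamma tk^{7/4}}\cos\big(t(c_0k^{3/2}-\gamma k^{7/4})\big)+o(1)\Big)\hat\vartheta_0 .
\]
\end{lemma}

\section{Algebraic lemmas}\label{S:alg}
In this section time is frozen. We assume $\psi\in H^1(\R^3)$ and $E\le E_0:=E(0)$, so that $F\ls F^{1/2}$. Statements involving $\mu$ are made for $\mu\in H^1$, in which case $\psi\in H^3$ by elliptic regularity. A subscript $c$ or $h$ on a function of $z$ denotes the shift, as in $v_c=v(\cdot-c)$.

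We start on a single vertical line.

\begin{lemma}\label{l:1d}
There is $\eps_0>0$ with the following property. Let $\chi-v\in H^1(\R)$ and suppose that $r:=\chi'-S(\chi)$ satisfies $\norm r\le\eps_0$. Then $\norm{\chi-v_c}+\norm{\chi-v_c}_\infty\ls\norm r$ for some $c\in\R$. Moreover, every $p\in H^1(\R;\R^2)$ satisfies
\begin{equation}\label{1d}
\norm p\le\sigma^{-1/2}\Big|\int S(\chi)p\,dz\Big|+C\big(\norm{p'+\sqrt2\chi p}+\norm r\norm p\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $c$ be a zero of $\chi$. The problem $f'+\sqrt2v_cf=g$, $f(c)=0$, is solved by
\[
f(z)=\int_c^z\frac{v_c'(z)}{v_c'(z')}\,g(z')\,dz',
\]
and the kernel is at most $4e^{-\sqrt2|z-z'|}$. The function $f=\chi-v_c$ solves $f'+(\sqrt2v_c+f/\sqrt2)f=r$. On the maximal interval around $c$ on which $|f|\le1$, the kernel of this equation is at most $4e^{-|z-z'|/\sqrt2}$. There $f$ is bounded by $C\norm r$ in $L^2$ and in $L^\infty$. For small $\eps_0$ the interval is therefore $\R$.

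Next write $p=v_c'\beta+p_1$ with $\beta\in\R^2$ and $p_1(c)=0$. The first kernel bound gives
\[
\norm{p_1}\ls\norm{p'+\sqrt2v_cp}\ls\norm{p'+\sqrt2\chi p}+\norm r\norm p .
\]
Since $\int S(\chi)p=\sigma\beta+O(\norm{p_1}+\norm r\norm p)$, we obtain \eqref{1d}.
\end{proof}

Every state, even one with droplets, differs from a curved front by a remainder that the energy controls.

\begin{lemma}\label{l:dec}
There is a Lipschitz function $h\in H^1(\R^2)$, depending measurably on $\psi$, such that $f:=\phi-v_h$ satisfies
\begin{gather}
\norm{\nabla h}+\norm{\nabla h}_\infty+\norm f_{H^1}+\norm{S-v_h'}\ls F^{1/2},\label{dec}\\
\norm h_\infty\ls1+\big(F\log(2+H)\big)^{1/2},\label{log}\\
\norm h^2\ls(1+\norm h_\infty)(H+F),\qquad H\ls\norm h^2+F,\qquad\norm{\nabla\psi}^2\ls H+F.\label{hH}
\end{gather}
In addition,
\begin{equation}\label{muL2}
\norm\mu\ls F^{1/2}+\norm{\nabla\mu}.
\end{equation}
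\end{lemma}
\begin{proof}
Let $R:=1+2E_0^{1/2}/\eps_0$. For $j\in\mathbb Z^2$ put $\Sigma_j:=Rj+(-R,R)^2$ and $e_j:=\int_{\Sigma_j\times\R}|q|^2\le2E_0$. Since $q_y=\nabla_y\phi$, the inequalities of Poincar\'e and Chebyshev give a point $y_j\in\Sigma_j$ with $\psi(y_j,\cdot)\in H^1(\R)$ and
\[
\norm{q_z(y_j)}_z^2\le\frac{3e_j}{4R^2}\le\eps_0^2,\qquad\int_{\Sigma_j}\norm{\phi(y)-\phi(y_j)}_z^2\,dy\ls e_j .
\]
Let $c_j$ be the smallest minimizer of $c\mapsto\int_{\Sigma_j\times\R}|\phi-v_c|^2$. By Lemma~\ref{l:1d} the minimum is $\ls e_j$. We have
\begin{equation}\label{shift}
\norm{v_c-v_{c'}}_z^2\sim\min\{|c-c'|^2,|c-c'|\}.
\end{equation}
Since the $e_j$ are bounded, overlapping squares thus satisfy $|c_i-c_j|^2\ls e_i+e_j$. Let $h$ interpolate the $c_j$ by means of a smooth partition of unity. Summing over $j$ gives the bounds on $\nabla h$ and $\norm f$ in \eqref{dec}.

On almost every line $\int_{\{|\phi|>1\}}S\,\partial_z\phi\,dz=0$, whence $\int_{\{|\phi|>1\}}S^2\le2F$. The difference $S-v_h'=S(\phi)-S(v_h)$ is $O(|f|)$ where $|\phi|\le2$ and $O(|S|)$ elsewhere. This bounds $\norm{S-v_h'}$. The identity $\nabla f=q+(S-v_h')e_z+v_h'\nabla h$ completes \eqref{dec}.

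The estimates \eqref{hH} follow from \eqref{dec}, \eqref{shift}, and $|v_h'-v'|\ls|v_h-v|$. Since $h$ is Lipschitz and $\int\min\{h^2,|h|\}\ls1+H$, we have $\norm h_\infty\ls1+H$ and hence $\norm h\ls1+H$. We now argue as in \cite{BG}. Comparing $h(y)$ with its averages over discs of radii $1$ and $L\ge2$ gives
\[
|h(y)|\ls\norm{\nabla h}_\infty+(\log L)^{1/2}\norm{\nabla h}+L^{-1}\norm h .
\]
The choice $L=2+H$ yields \eqref{log}. Finally, testing \eqref{mu} with $\mu$ gives $\norm\mu^2\ls F^{1/2}(\norm{\nabla\mu}+\norm\mu+\norm f_3\norm\mu_6)$, which implies \eqref{muL2}.
\end{proof}

From now on $\Lambda$ denotes a number with $\Lambda\ge1+\norm h_\infty$. Each of the weights $\omega=v_h'$, $v_h-v$, $(v_h-v)/h$ is $O(e^{-(|z|-\Lambda)_+})$. Minkowski's inequality and Plancherel's theorem therefore give
\begin{equation}\label{loc}
\int_\R(1+|z|)\,|\widehat{\omega g}|\,dz=[\Lambda^2\norm g]_2\qquad\text{for $g\in L^2(\R^3)$ or $g\in L^2(\R^2)$.}
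\end{equation}
We also need the even, exponentially decaying function $a(z):=\int_z^\infty z'v'(z')\,dz'$.

\begin{lemma}\label{l:mom}
We have
\begin{align}
\int v_h'\,q_y\,dz&=-\sigma\nabla h+\nabla O_2(F^{1/2})+O_1(F),\label{m1}\\
\int v_h'\,\mu\,dz&=\dv O_2(F^{1/2})+O_1(F),\label{m2}\\
\int v_h'\,q_z\,dz&=\int a_h\,\partial_z\mu\,dz+\dv O_2(F^{1/2})+O_1(F).\label{m3}
\end{align}
\end{lemma}
\begin{proof}
For \eqref{m1} use $q_y=-v_h'\nabla h+\nabla_yf$ and $\int v_h'\nabla_yf=\nabla\int v_h'f+\nabla h\int v_h''f$. For a smooth, exponentially decaying $g(z)$, formula \eqref{mu} gives
\[
\int\mu g_h\,dz=\int q_z\,(g'+\sqrt2vg)_h\,dz-\dv\!\int g_hq_y\,dz-\nabla h\cdot\!\int g_h'q_y\,dz+\sqrt2\int fg_hq_z\,dz .
\]
The function $g'+\sqrt2vg$ vanishes for $g=v'$ and equals $v'$ for $g=zv'=-a'$. These two choices give \eqref{m2} and \eqref{m3}.
\end{proof}

The next inequality is the reason why large data are allowed. It says that once the chemical potential is small, the energy resides in long waves.

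\begin{lemma}\label{l:eed}
For every $\eps>0$ there is $\delta>0$ such that $\norm\mu\le\delta$ implies, for all $K\in(0,1]$,
\[
(2F)^{1/2}\le\sigma^{1/2}\norm{P_K\nabla h}+(\eps+CK)F^{1/2}+C\big(\norm\mu+K^{-2}\norm{\nabla\mu}\big).
\]
\end{lemma}
\begin{proof}
We first show that $\beta:=\sup_{y_0}\norm{q_z}_{L^2(B_1(y_0)\times\R)}$ is small. Let $\chi(y)$ equal $1$ on $B_1(y_0)$, vanish outside $B_L(y_0)$, and equal $1-\log|y-y_0|/\log L$ in between. Test \eqref{force} with the horizontal field $\xi=\chi\,(y-y_0)$. Because $y$ is two-dimensional, the terms $\chi|q_y|^2$ cancel:
\[
\int\mu\,q_y\cdot\xi=\int q_y\otimes q_y:\nabla\xi-\tfrac12|q|^2\dv\xi=-\int\chi\,q_z^2+O(F/\log L).
\]
Hence $\beta^2\ls1/\log L+L\norm\mu$ for all $L\ge2$. So $\beta$ is as small as we wish if $\delta$ is small.

Next we turn this into a global bound. Let $\mathcal L:=\partial_z+\sqrt2\phi$ and $\mathcal L^*:=-\partial_z+\sqrt2\phi$. Then
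\[
\mu=-\dv_yq_y+\mathcal L^*q_z,\qquad\mathcal Lq_y=\nabla_yq_z,\qquad\sqrt2\,\partial_z\phi=1-\phi^2+\sqrt2q_z .
\]
Integration by parts gives $\int(\dv_yq_y)^2=\int|\nabla_yq_y|^2$ and
\begin{align*}
-\int\dv_yq_y\;\mathcal L^*q_z&=\int|\nabla_yq_z|^2+\sqrt2\,|q_y|^2q_z,\\
\int(\mathcal L^*q_z)^2&=\int(\partial_zq_z)^2+(1+\phi^2)q_z^2+\sqrt2\,q_z^3 .
\end{align*}
Set $N^2:=\norm{q_z}_{H^1}^2+\norm{\nabla_yq_y}^2$. These identities and the embedding $H^1\subset L^4$ on unit cubes show that
\[
N^2\le\norm\mu^2+C\int|q|^2|q_z|\le\norm\mu^2+C\beta\norm q_{H^1}^2 .
\]
We have $\partial_zq_y=\nabla_yq_z-\sqrt2\phi q_y$ and $\norm{\phi q_y}\le\norm{q_y}+\norm f_6\norm{q_y}_3$. Interpolating $\norm{q_y}_3$ and absorbing, we find $\norm q_{H^1}\ls N+F^{1/2}$. For small $\delta$ it follows that
\begin{equation}\label{N}
N\ls\norm\mu+\beta^{1/2}F^{1/2}\ls1 .
\end{equation}
Ladyzhenskaya's inequality in $y$ then shows that $j(y):=\norm{q_z}_z\norm{q_y}_z$ satisfies $\norm j\ls N$.

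Define a second height $g$ by $\sigma g:=\int\Phi(v)-\Phi(\phi)\,dz$, so that $\sigma\nabla g=-\int Sq_y\,dz$. Since $\int\Phi(v)-\Phi(v_h)\,dz=\sigma h$, we have $|g-h|\ls\int v_h'|f|+f^2+|f|^3\,dz$. The embeddings of $H^1(\R^3)$ into $L^4_yL^2_z$ and $L^6_yL^3_z$ give
\begin{equation}\label{gh}
\norm{g-h}\ls F^{1/2}.
\end{equation}
On lines with $\norm{q_z}_z\le\eps_0$ we apply \eqref{1d} to $p=q_y$. On all other lines $\norm{q_y}_z\le j/\eps_0$. Therefore
\begin{equation}\label{qg}
(2F)^{1/2}\le\sigma^{1/2}\norm{\nabla g}+CN .
\end{equation}

It remains to remove the short waves from $g$. Integrating the vertical component of \eqref{force} in $z$ gives
\[
\sigma\Delta g=\int\mu v_h'\,dz-\int f\,\partial_z\mu\,dz+\dv\int q_zq_y\,dz .
\]
The first term is $O_2(\norm\mu^{1/2}\norm{\nabla\mu}^{1/2})$. The second is $O_{4/3}(\norm{\nabla\mu})$, and $L^{4/3}(\R^2)\subset\dot H^{-1/2}$. Thus
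\[
\norm{(1-P_K)\nabla g}\ls K^{-1}\norm\mu^{1/2}\norm{\nabla\mu}^{1/2}+K^{-1/2}\norm{\nabla\mu}+\norm j\ls\norm\mu+K^{-2}\norm{\nabla\mu}+N .
\]
Combining this with \eqref{N}, \eqref{gh}, and \eqref{qg} proves the lemma.
\end{proof}

The height $h$ obeys no useful evolution equation, so we replace it by a linear functional of $\psi$. Given a parameter $t\ge1$, set
\[
K:=t^{-1/5},\qquad\tau_0:=t^{1/5},\qquad\ell:=k+t^{-4/7},\qquad\rho(z):=e^{-\ell^2z^2},
\]
and define
\begin{equation}\label{eta}
\hat\eta(k):=-\tfrac12\,\mathbf 1_{\{k\le k_0\}}\int\hat\psi\,\rho\,dz,\qquad X:=(P_{k_0}u,\eta).
\end{equation}
Note that $1-\rho\ls\ell|z|$, $|\rho'|\ls\ell$, $\norm\rho_z\ls\ell^{-1/2}$, and $\norm{\rho''}_z\ls\ell^{3/2}$.

\begin{lemma}\label{l:X}
We have
\begin{align}
k|\hat\eta-\hat h|&\le\ell^{1/2}[\Lambda^2F^{1/2}]_2\qquad\text{for }k\le k_0,\label{eta1}\\
\norm{\eta-h}&\ls\Lambda^2\big(t^{2/7}F^{1/2}+t^{-4/7}\norm h\big).\label{eta2}
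\end{align}
For every $\eps\in(0,1)$ there is $\delta>0$ such that $\Lambda^2t^{-1/10}\le\delta$ implies
\begin{equation}\label{lower}
\norm{P_KX}\le(1+\eps)(2E)^{1/2}.
\end{equation}
If in addition $\norm\mu\le\delta$, then
\begin{equation}\label{upper}
(2E)^{1/2}\le(1+\eps)\norm{U(\tau_0)X}+C\big(\norm\mu+t^{2/5}D^{1/2}\big).
\end{equation}
\end{lemma}
\begin{proof}
Since $\int v_h-v\,dz=-2h$, we have for $k\le k_0$
\[
|\hat\eta-\hat h|\ls\ell^{-1/2}\norm{\hat f}_z+\ell J,\qquad J:=\int|z|\,|\widehat{v_h-v}|\,dz .
\]
By \eqref{loc} and $\nabla_y(v_h-v)=-v_h'\nabla h$, we have $J=[\Lambda^2\norm h]_2$ and $kJ=[\Lambda^2F^{1/2}]_2$. Together with $\norm{(1-P_{k_0})h}\ls F^{1/2}$, this gives \eqref{eta1} and \eqref{eta2}.

For small $\delta$ we have $K\le k_0$, and \eqref{eta1} implies
\begin{equation}\label{eta3}
\norm{P_K\nabla(\eta-h)}\ls\Lambda^2t^{-1/10}F^{1/2}.
\end{equation}
By \eqref{m1} and the Cauchy-Schwarz inequality, $\sigma^{1/2}\norm{P_K\nabla h}\le\norm{q_y}+CKF^{1/2}$. This proves \eqref{lower}.

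Lemma~\ref{l:eed}, \eqref{eta3}, and $\norm{(1-P_K)u}\ls K^{-1}D^{1/2}$ give \eqref{upper} with $X':=P_KX$ in place of $U(\tau_0)X$. Let $Y(\tau)=(w,\vartheta):=U(\tau)X'$. By \eqref{lin} and \eqref{trace},
\begin{align*}
\norm{X'}^2-\norm{Y(\tau_0)}^2&\le2\langle X',X'-Y(\tau_0)\rangle\ls\int_0^{\tau_0}D^{1/2}\norm{\nabla w}+K^{3/2}\norm{X'}^2\,d\tau\\
&\ls\tau_0^{1/2}D^{1/2}\norm{X'}+t^{-1/10}\norm{X'}^2 .
\end{align*}
Divide by $\norm{X'}\ge\norm{Y(\tau_0)}$ and use $\norm{Y(\tau_0)}\le\norm{U(\tau_0)X}$ to obtain \eqref{upper}.
\end{proof}

\section{Differential lemmas}\label{S:diff}
We now consider a weak solution as in Theorem~\ref{t:main}. We set
\[
Q:=(E+D)^{1/2},\qquad\Lambda=\Lambda(t):=1+\sup_{s\le t}\norm{h(s)}_\infty .
\]
Note that $E+\norm\mu\ls Q$ by \eqref{muL2}. A crude bound on the distance suffices to control $\Lambda$.

\begin{lemma}\label{l:crude}
We have $H(t)\ls(1+t)^2$ and $\Lambda^2\ls\log(2+t)$. If $H\ls1$, or if $E\ls(1+t)^{-\alpha}$ for some $\alpha>0$, then $\Lambda\ls1$.
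\end{lemma}
\begin{proof}
Since $\partial_t\psi\in L^2_{loc}H^{-1}$, we may test \eqref{psi} with $\psi$. By \eqref{hH},
\[
\tfrac12\tfrac{d}{dt}H=-m\int\nabla\mu\cdot\nabla\psi-\int u_zv'\psi\ls(1+D^{1/2})(1+H)^{1/2}.
\]
Now use $\int_0^\infty D\le E_0$ and \eqref{log}.
\end{proof}

Fix $t\ge1$ and define $X(s)$ for $0\le s\le t$ by \eqref{eta}, always with the same parameter $t$. Let $\eta^{\rm lin}(t)$ be the second component of $U(t)X(0)$. We measure the deviation from the linear flow by
\[
R_0(t):=\norm{U(\tau_0)X(t)-U(t+\tau_0)X(0)},\qquad R_1(t):=\norm{\eta(t)-\eta^{\rm lin}(t)}.
\]

\begin{lemma}\label{l:wave}
We have
\begin{align}
R_0&\ls\Lambda^2\int_0^t(\tau_0+t-s)^{-8/7}Q+(\tau_0+t-s)^{-3/4}D^{1/2}\,ds,\label{R0}\\
R_1&\ls\Lambda^2\int_0^t(1+t-s)^{-4/7}Q+(1+t-s)^{-2/7}D^{1/2}\,ds.\label{R1}
\end{align}
If $H\ls1$, then
\begin{equation}\label{R0b}
R_0\ls t^{-5/4}+\tau_0^{-1/4}E(t)^{1/2}+\int_0^t(\tau_0+t-s)^{-8/7}Q\,ds .
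\end{equation}
If $H\ls1$ and $E\ls(1+t)^{-16/7}$, then
\begin{equation}\label{Ro}
R_0=o(t^{-8/7}),\qquad R_1=o(t^{-4/7}).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: Duality.} We treat $R_\iota$ for $\iota=0,1$ simultaneously. Let $Y_0$ have Fourier support in a compact subset of $\{0<k\le k_0\}$.
For $\iota=0$ we require $\norm{Y_0}\le1$ and put $\tau:=\tau_0+t-s$.
For $\iota=1$ we require $Y_0=(0,\vartheta_0)$ with $\sigma\norm{\Delta\vartheta_0}\le1$ and put $\tau:=t-s$.
With $(w,\vartheta):=U(\tau)Y_0$, let
\[
\Theta(s):=\int u(s)\cdot w\,dx-\sigma\int\nabla\eta(s)\cdot\nabla\vartheta\,dy .
\]
The adjoint of $U$ is its conjugate by the reflection $(w,\vartheta)\mapsto(w,-\vartheta)$. Hence $R_\iota=\sup_{Y_0}|\Theta(t)-\Theta(0)|$.

The field $w$ belongs to $C([0,t];H^1)\cap C^1([0,t];L^2)$ and so can be used to test the momentum equation. By \eqref{force} and \eqref{lin}, the viscous terms cancel and
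\begin{equation}\label{dTheta}
\begin{split}
\Theta'={}&\int(u\otimes u+q\otimes q):\nabla w+Sq\cdot\nabla w_z\,dx+\sigma\int\nabla\eta\cdot\nabla_yw_z(\cdot,0)\,dy\\
&-\sigma\int\nabla\big(\partial_s\eta-u_z(\cdot,0)\big)\cdot\nabla\vartheta\,dy .
\end{split}
\end{equation}

The function $n:=k^\iota|\hat Y_0|$ is $[1]_2$. With $G=G(k,\tau)$, define for $k\le k_0$
\begin{align*}
G_0&:=k^{1/2-\iota}G+(1-\iota)\tau^{-1/4}e^{-c\tau k^2},\\
G_1&:=k^{1-\iota}\ell^{1/4}G+(1-\iota)\tau^{-3/4}e^{-c\tau k^2/2},\\
G_2&:=k^{1-\iota}\ell\,G+(1-\iota)\tau^{-5/4}e^{-c\tau k^2/4}.
\end{align*}
Lemma~\ref{l:lin} gives, uniformly in $z$,
\begin{equation}\label{dual}
|\hat w|\ls G_0n,\quad|\widehat{\nabla w}|\ls G_1n,\quad|\partial_\tau\hat w|\ls G_2n,\quad k|\hat\vartheta|+k^{-1/2}|\hat w_z(k,0)|\ls k^{-\iota}Gn .
\end{equation}
Since $\ell\ls k+(1+\tau)^{-4/7}$, we have $kG_0\ls G_1$ and $\ell G_1\ls G_2$. By scaling, the following norms in $k$ are $\ls(1+\tau)^{-\theta}$, with $\theta$ as listed:
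\begin{equation}\label{table}
\begin{array}{c|ccc}
&\norm{G_2}_\infty&\norm{G_1}_2&\norm{G_0}_2+\norm{kG_0}_\infty\\\hline
\iota=0&8/7&5/4&3/4\\
\iota=1&4/7&5/7&2/7
\end{array}
\end{equation}
We call a term \emph{admissible} if it is bounded by
\begin{equation}\label{adm}
\int\big(G_2\,[\Lambda(s)^2Q(s)]_2+G_1\,[Q(s)]_\infty\big)\,n\,dk,
\end{equation}
where the functions in brackets depend on neither $t$ nor $Y_0$. By \eqref{table}, such a term is $\ls\Lambda^2(1+\tau)^{-(8-4\iota)/7}Q$.

\emph{Step 2: Admissible terms.} For the last integral in \eqref{dTheta}, equation \eqref{psi} gives
\[
2\partial_s\hat\eta=-m\int\hat\mu\,(\rho''-k^2\rho)\,dz+\int ik\cdot\widehat{\psi u_y}\,\rho-\widehat{\psi u_z}\,\rho'\,dz+\int\hat u_zv'\rho\,dz .
\]
Split $\psi u=fu+(v_h-v)u$. The first part has $L^1$ norm $\ls E$, and \eqref{loc} applies to the second. Using also $\int v'=2$ and \eqref{trace}, we get
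\[
|\partial_s\hat\eta-\hat u_z(k,0)|\le\ell\,\big([\Lambda^2Q]_2+[E]_\infty\big).
\]
Since $k^2\ell|\hat\vartheta|\ls\min\{G_1,G_2\}\,n$, the last integral in \eqref{dTheta} is admissible.

The fields $u\otimes u$, $q\otimes q$, and $(S-v_h')q$ have $L^1$ norm $\ls E$, so their contributions are admissible. In $\int v_h'q\cdot\nabla w_z$ we replace $\nabla w_z$ by its value at $z=0$. Because $\partial_z\nabla w_z=-\nabla\dv_yw_y$, the Fourier transform of the difference is $O(|z|kG_1n)$. By \eqref{loc}, the error is admissible.

The horizontal part of what is left combines with the term containing $\nabla\eta$. By \eqref{m1} and \eqref{eta1}, the Fourier transform of $\int v_h'q_y\,dz+\sigma\nabla\eta$ is bounded by $\ell^{1/2}[\Lambda^2Q]_2+[F]_\infty$. It is multiplied by $k|\hat w_z(k,0)|\ls k^{3/2-\iota}Gn$, so this contribution is admissible too.

In the vertical part, $\int v_h'q_z\,dz$ is multiplied by $b:=\partial_zw_z(\cdot,0)=-\dv_yw_y(\cdot,0)$. We have
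\begin{equation}\label{b}
|\hat b|\ls kG_0n,\qquad|\partial_\tau\hat b|\ls kG_2n .
\end{equation}
So the last two terms of \eqref{m3} are admissible. We have shown that
\begin{equation}\label{rest}
\Theta'=\int b\,a_h\,\partial_z\mu\,dx+\text{admissible terms}.
\end{equation}
The integral is $\ls\norm{kG_0}_\infty D^{1/2}$. This proves \eqref{R0} and \eqref{R1}.

\emph{Step 3: The remaining integral is almost a time derivative.} Let $H\ls1$. Then $\Lambda+\norm h+\norm{\nabla\psi}\ls1$ by Lemma~\ref{l:dec}. Since $\int(a_h-a)\partial_z\mu\,dz=O_1(D^{1/2})$, we may replace $a_h$ by $a$ in \eqref{rest}. Let $A(z):=\int_0^za$, which is odd and bounded, and let $Z:=\int\hat\psi A\rho\,dz$. By \eqref{psi},
\begin{align*}
\partial_sZ+m\int a\,\partial_z\hat\mu\,dz={}&m\int a(1-\rho)\partial_z\hat\mu+\big((A\rho')'-k^2A\rho\big)\hat\mu\,dz\\
&-\int\widehat{u\cdot\nabla\psi}\,A\rho\,dz-\int\big(\hat u_z-\hat u_z(k,0)\big)v'A\rho\,dz,
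\end{align*}
where we used that $v'A\rho$ is odd. The right-hand side is bounded by $\ell[Q]_2+[Q]_\infty$. Its product with $\hat b$ is therefore admissible.

We integrate the product of $\partial_sZ$ and $\hat b$ by parts in time. Splitting $\psi=(v_h-v)+f$ gives
\[
k|Z|\ls\int|\widehat{v_h'\nabla h}|\,dz+\norm{\hat f}_z=[F^{1/2}]_2 .
\]
By \eqref{b}, the product of $Z$ and $\partial_\tau\hat b$ is admissible. At $s=0$ we have $|Z|\ls\norm{\psi_0}_1$, so the boundary term is $\ls\norm{G_1}_2$. This is $O(t^{-5/4})$ for $\iota=0$ and $O(t^{-5/7})$ for $\iota=1$. At $s=t$ the boundary term vanishes for $\iota=1$. For $\iota=0$ it is $\ls\norm{G_0}_\infty F^{1/2}\ls\tau_0^{-1/4}E(t)^{1/2}$. This proves \eqref{R0b}.

\emph{Step 4: Proof of \eqref{Ro}.} By assumption and \eqref{EI}, $\int_{t/2}^\infty D\ls t^{-16/7}$, and $Q$ is integrable in time. The boundary terms of Step 3 are of lower order. So is the integral of \eqref{adm} over $[t/2,t]$, which is $O(\tau_0^{-1/7}t^{-8/7})$ for $\iota=0$ and $O(t^{-5/7})$ for $\iota=1$. On $[0,t/2]$, the part of \eqref{adm} containing $G_1$ is of lower order by \eqref{table}.

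Finally, for $s\le t/2$ the function $t^{(8-4\iota)/7}G_2$ is uniformly bounded. It tends to zero as $t\to\infty$ for fixed $s$ and $k\neq0$. Dominated convergence, first in $k$ and then in $s$, gives
\[
\int_0^{t/2}\norm{G_2\,[Q(s)]_2}_2\,ds=o(t^{-(8-4\iota)/7}).\qedhere
\]
\end{proof}

We next evaluate the linear flow on the data. Put $e_\infty:=\frac{\sigma\Gamma(16/7)}{28\pi}(2\gamma)^{-16/7}M^2$.

\begin{lemma}\label{l:data}
We have $\norm{U(t+\tau_0)X(0)}\ls t^{-3/4}$ and $\norm{\eta^{\rm lin}}\ls t^{-2/7}$. Under the assumptions of Theorem~\ref{t:main}(ii), $\norm{U(t+\tau_0)X(0)}\ls t^{-8/7}$. In that case both $\norm{U(t+\tau_0)X(0)}^2$ and $\norm{P_KU(t+\tau_0)X(0)}^2$ equal $(2e_\infty+o(1))t^{-16/7}$, and $\norm{\eta^{\rm lin}-h_\infty}=o(t^{-4/7})$.
\end{lemma}
\begin{proof}
We estimate the contribution of $u_0$ by the duality of the previous proof, at $s=0$. It is at most $\sup_{Y_0}|\int u_0\cdot w|\ls\norm{u_0}_1\norm{G_0}_2$. An integrable divergence-free field has mean zero, so it is also $\ls\norm{|x|u_0}_1\norm{G_1}_2$. By \eqref{table}, the first bound suffices for (i), and the second is of lower order in (ii).

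For the contribution of $\eta(0)$, note that $|\hat\eta(k,0)|\le\norm{\psi_0}_1$. Moreover, $\hat\eta(k,0)\to-M/2$ as $k\to0$ and $t\to\infty$. Rescale $k=t^{-4/7}k'$, apply the last part of Lemma~\ref{l:lin}, and use dominated convergence. The constant is
\[
\frac{\sigma M^2}4\cdot\frac1{2\pi}\int_0^\infty k^3e^{-2\gamma k^{7/4}}dk=2e_\infty.\qedhere
\]
\end{proof}

It remains to control the chemical potential. In the bulk it diffuses, and the interface acts on it nearly as a Dirichlet boundary. The distance $H$ enters at this point.

\begin{lemma}\label{l:bulk}
For almost every sufficiently large $t$,
\[
\norm{\mu}\ls t^{49/100}D^{1/2}+I(t)+\Lambda^2t^{-1/2}E^{1/2}+\Lambda^2t^{-6/5}\Big(\sup_{s\le t}H+\int_0^tQ+H^{1/2}Q^{1/2}D^{1/4}\,ds\Big).
\]
Here $I(t)=t^{-3/4}$ in general, and $I(t)=t^{-5/4}$ if $|x|\psi_0\in L^1$.
\end{lemma}
\begin{proof}
For small $\zeta>0$ define functions of $z$ by
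\[
\chi_1:=\tfrac12v'*\sin(\zeta z),\qquad\chi_2:=\tfrac12v'*\big(\sin(\zeta|z|)-c_\zeta\cos(\zeta z)\big).
\]
We choose $c_\zeta=O(\zeta)$ so that $\int\chi_2v'=0$. Then $\chi=(\chi_1,\chi_2)$ satisfies
\[
\chi''+\zeta^2\chi=(0,\zeta v'),\qquad\int\chi v'\,dz=0,\qquad|\chi'|\ls\zeta,\qquad|\chi|\ls\min\{1,\zeta(1+|z|)\}.
\]
Let $r:=t^{-49/100}$ and $\T g(k,\zeta):=\int\hat g\chi\,dz$. Write $\norm\cdot_*$ for the $L^2$ norm over $\{k\le r,\ 0<\zeta\le r\}$. By Plancherel's theorem $\T$ is bounded on $H^{-1}$. Furthermore,
\begin{gather}
\norm{\T g}_*\ls r^{3/2}\norm g_1,\qquad\norm{\T\dv g}_*\ls r^{5/2}\norm g_1,\label{T1}\\
\T\Delta g=-(k^2+\zeta^2)\T g+\Big(0,\zeta\int\hat gv'\,dz\Big).\label{T2}
\end{gather}

\emph{Step 1: $\T\mu$ controls $\mu$.} The vertical convolution $\bar\mu:=\frac12v'*\mu$ satisfies $\norm{\bar\mu-\mu}\ls\norm{\nabla\mu}$. We compute $\norm{\bar\mu}^2$ from the sine transforms of its odd and even parts on $\{z>0\}$. The region $k>r$ contributes $O(r^{-2}\norm{\nabla\mu}^2)$. After an integration by parts in $z$, the region $\zeta>r$ contributes $O(r^{-2}\norm{\nabla\mu}^2+r^{-1}\norm{\bar\mu(\cdot,0)}^2)$, and $\norm{\bar\mu(\cdot,0)}^2\le\norm\mu\norm{\nabla\mu}$. In the remaining region, the transforms agree with $\T\mu$ up to an error of norm $O(r\norm\mu)$. For small $r$ we conclude that
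\begin{equation}\label{B1}
\norm\mu\ls\norm{\T\mu}_*+r^{-1}D^{1/2}.
\end{equation}

\emph{Step 2: $\T\mu$ is close to $2\T\psi$.} Inserting $\phi=v_h+f$ into the definition of $\mu$ gives
\[
\mu-2f=-\Delta f+\dv_y(v_h'\nabla h)-3\sqrt2\,v_h'f+3v_hf^2+f^3 .
\]
Apply \eqref{T2} to the first term, \eqref{loc} to the next two, and \eqref{T1} to the last two. This gives $\norm{\T(\mu-2f)}_*\ls\Lambda^2r^{3/2}F^{1/2}$. The function $c\mapsto\int(v_c-v)\chi\,dz$ vanishes at $c=0$ together with its derivative, and its second derivative is $O(\zeta)$. Hence $\norm{\T(\psi-f)}_*\ls r^{5/2}\norm h^2$. By \eqref{hH},
\begin{equation}\label{B2}
\norm{\T\mu-2\T\psi}_*\ls\Lambda^2\big(r^{3/2}E^{1/2}+r^{5/2}H\big).
\end{equation}

\emph{Step 3: Evolution of $\T\psi$.} By \eqref{psi} and \eqref{T2},
\begin{align*}
\big(\partial_s+2m(k^2+\zeta^2)\big)\T\psi={}&-m(k^2+\zeta^2)(\T\mu-2\T\psi)+m\Big(0,\zeta\int\hat\mu v'\,dz\Big)\\
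&-\T\dv(\psi u)-\T(u_zv').
\end{align*}
The first term is controlled by \eqref{B2}. For the second we use \eqref{m2} and
\[
\int\mu\,(v'-v_h')\,dz=\int(v_h-v)\,\partial_z\mu\,dz=O_1(\norm hD^{1/2}).
\]
For the third we use \eqref{T1} and
\[
\norm{\psi u}_1\le\norm{fu}_1+2\int|h|\sup_z|u|\,dy\ls E+\norm hE^{1/4}D^{1/4}.
\]
The fourth is $O(\zeta k\norm{\hat u}_z)$, by $\int\chi v'=0$ and \eqref{trace}. In view of \eqref{hH}, the right-hand side has norm
\[
\ls\Lambda^2\Big(r^{9/2}H+r^{5/2}\big(Q+H^{1/2}Q^{1/2}D^{1/4}\big)\Big).
\]
Finally $|\T\psi_0|\ls1$, and $|\T\psi_0|\ls\zeta$ if $|x|\psi_0\in L^1$. So $\norm{e^{-2mt(k^2+\zeta^2)}\T\psi_0}_*\ls I(t)$. Since $r^{5/2}+tr^{9/2}\ls t^{-6/5}$, the lemma follows from Duhamel's formula, \eqref{B1}, and \eqref{B2}.
\end{proof}

\section{Proof of main theorem}\label{S:proof}
Consider the statement
\begin{equation}\tag{$P_\alpha$}
E(t)\ls(1+t)^{-\alpha}\qquad\text{for all }t\ge0 .
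\end{equation}
It holds for $\alpha=0$, and we improve it in finitely many steps. Only large $t$ matter. By \eqref{EI}, $(P_\alpha)$ implies $\int_{t/2}^\infty D\ls t^{-\alpha}$. H\"older's inequality on dyadic intervals then gives
\begin{equation}\label{ints}
\begin{gathered}
\int_0^tQ\ls1+t^{1-\alpha/2}\log t,\qquad\int_0^tD^{1/2}\ls1+t^{1/2-\alpha/2}\log t,\\
\int_0^tQ^{1/2}D^{1/4}\ls1+t^{3/4-\alpha/2}\log t .
\end{gathered}
\end{equation}
Fix $\theta\in[1/2,1)$. Every interval $[\theta T,T]$ with $T$ large contains a \emph{good time} $t$. By this we mean that \eqref{EI} holds with starting time $t$, that $\mu(t)\in H^1$, that Lemma~\ref{l:bulk} applies at $t$, and that $D(t)\le C_\theta t^{-1-\alpha}$. At such a time
\begin{equation}\label{good}
E(T)\le E(t),\qquad t^{49/100}D(t)^{1/2}\le C_\theta^{1/2}\,t^{-\alpha/2-1/100}.
\end{equation}
We take $\theta=1/2$ until the last part of the proof.

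\begin{proof}[Proof of Theorem~\ref{t:main}]
We begin with (i). Assume $(P_\alpha)$ with $0\le\alpha\le3/2$. Split the integrals in \eqref{R0} and \eqref{R1} at $t/2$. Using \eqref{ints} on the first half and the Cauchy-Schwarz inequality on the second, we obtain
\[
R_0\ls\Lambda^2\big(t^{-\alpha/2-1/35}+t^{-3/4}\big),\qquad R_1\ls\Lambda^2\big(t^{3/7-\alpha/2}\log t+t^{-2/7}\big).
\]
Since $\Lambda^2\ls\log t$, the last term in \eqref{eta2} can be absorbed. Lemma~\ref{l:data} and \eqref{hH} then give
\begin{equation}\label{Hbd}
H^{1/2}\ls\Lambda^2\big(t^{3/7-\alpha/2}\log t+t^{-2/7}\big).
\end{equation}
We insert this into Lemma~\ref{l:bulk}. Up to logarithms, $\sup_{s\le t}H$ is at most $1+t^{6/7-\alpha}$, and the time integral is at most $t^{3/7+3/4-\alpha/2}$. Since
\[
\frac65-\frac37-\frac34=\frac3{140}>\frac1{50},
\]
we find $\norm\mu\ls t^{-\alpha/2-1/100}+t^{-3/4}$ at good times. In particular $\norm\mu$ is small at large good times, and \eqref{upper} applies. It yields
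\[
E^{1/2}\ls\norm{U(t+\tau_0)X(0)}+R_0+\norm\mu+t^{2/5}D^{1/2}\ls t^{-\alpha/2-1/100}+\Lambda^2t^{-3/4}.
\]
By \eqref{good} this bound extends to all large times. For $\alpha=0$ it gives $(P_{1/50})$, and then $\Lambda\ls1$ by Lemma~\ref{l:crude}. From here on $(P_\alpha)$ implies $(P_{\min\{\alpha+1/50,\,3/2\}})$, so we reach $(P_{3/2})$. Together with \eqref{Hbd} for $\alpha=3/2$, this proves \eqref{rate1}.

\medskip
We turn to the upper bound in (ii). We now know that $H\ls1$. Assume $(P_\alpha)$ with $3/2\le\alpha\le16/7$. By \eqref{R0b} and \eqref{ints},
\begin{equation}\label{R0c}
R_0\ls t^{-\alpha/2-1/35}+t^{-8/7}.
\end{equation}
At good times, Lemma~\ref{l:bulk} and $Q^{1/2}D^{1/4}\le Q$ give
\begin{equation}\label{muc}
\norm\mu+t^{2/5}D^{1/2}\ls t^{-\alpha/2-1/100}+t^{-6/5}.
\end{equation}
So \eqref{upper}, Lemma~\ref{l:data}, and \eqref{good} imply $(P_{\min\{\alpha+1/50,\,16/7\}})$. After finitely many steps we have $(P_{16/7})$.

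\medskip
It remains to identify the asymptotics. Estimate \eqref{Ro} is now available. For all large $t$, \eqref{lower} and the contractivity of $U$ give
\[
(1+\eps)(2E)^{1/2}\ge\norm{P_KU(t+\tau_0)X(0)}-R_0=\big((2e_\infty)^{1/2}+o(1)\big)t^{-8/7}.
\]
Hence $\liminf t^{16/7}E(t)\ge e_\infty$. For any fixed $\theta$, the left-hand side of \eqref{muc} is $o(t^{-8/7})$ at good times. There \eqref{upper} gives $E(t)\le(e_\infty+o(1))t^{-16/7}$. By \eqref{good}, $\limsup T^{16/7}E(T)\le\theta^{-16/7}e_\infty$. Letting $\theta\to1$ proves the first limit in \eqref{rate2}.

By \eqref{Ro} and Lemma~\ref{l:data}, $\norm{\eta-h_\infty}=o(t^{-4/7})$. Since $\norm h\ls1$ by \eqref{hH}, and in fact $\norm h\to0$ by \eqref{rate1}, estimate \eqref{eta2} gives $\norm{h-\eta}=o(t^{-4/7})$. Now \eqref{profile} follows from $\norm{\phi-v_{h_\infty}}\ls\norm f+\norm{h-h_\infty}$.

Finally, $\norm{v_{h_\infty}-v+h_\infty v'}\ls\norm{h_\infty}_\infty\norm{h_\infty}=o(t^{-4/7})$. Thus $H=\sigma\norm{h_\infty}^2+o(t^{-8/7})$. After rescaling $k$, the Riemann-Lebesgue lemma allows us to replace the squared cosine by $\frac12$. Therefore
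\[
\lim_{t\to\infty}t^{8/7}H=\frac{\sigma M^2}8\cdot\frac1{2\pi}\int_0^\infty k\,e^{-2\gamma k^{7/4}}dk=\frac{\sigma\Gamma(8/7)}{28\pi}(2\gamma)^{-8/7}M^2.\qedhere
\]
\end{proof}

\begin{rem}[The exponent $3/2$ is optimal]\label{r:opt}
Let $\phi_0=v$ and $u_0=\sum_{j\ge1}j^{-2}2^{-3j}\bar u(2^{-j}x)$, where $\bar u=(\partial_2,-\partial_1,0)e^{-|x|^2}$. Then $u_0\in L^1\cap L^2$. The full Fourier transforms of the summands are pointwise nonnegative multiples of one vector. Keeping only a summand with $4^j\sim t$ gives $\norm{e^{\nu t\Delta}u_0}\gtrsim t^{-3/4}(\log t)^{-2}$.

Since $u_0$ is horizontal, $U(t)X(0)=(P_{k_0}e^{\nu t\Delta}u_0,0)$. Suppose that $(P_\alpha)$ held for some $\alpha\in(3/2,2)$. Then \eqref{lower} and \eqref{R0c}, which does not use the moment assumption, would give $\norm{P_Ke^{\nu(t+\tau_0)\Delta}u_0}\ls t^{-\alpha/2}$. The frequencies $k>K$ decay faster than any power of $t$, so this is a contradiction.
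\end{rem}

\appendix
\section{Linear capillary waves}\label{S:lin}
\begin{proof}[Proof of Lemma~\ref{l:lin}]
Fix $k$, normalize $|\hat Y_0|=1$, and write $\omega:=k^{3/2}$, $b:=k\hat\vartheta$, and $\Delta=\partial_z^2-k^2$. The Leray projection of $\delta_{\{z=0\}}e_z$ is
\[
\Pi:=\tfrac12e^{-|k||z|}\,(-ik\operatorname{sgn}z,\ |k|),\qquad\norm\Pi_z^2=k/2,\qquad\sup_z|\Pi|\le k .
\]
System \eqref{lin} reads $\partial_t\hat w=\nu\Delta\hat w-\sigma kb\,\Pi$ and $b'=k\hat w_z(k,0)$. The term $e^{\nu t\Delta}\hat w_0$ obeys the claimed bounds by the standard heat kernel estimates. It remains to consider $b$, $b'$, and
\[
w^f:=-\sigma k\int_0^te^{\nu(t-s)\Delta}\Pi\;b(s)\,ds .
\]

\emph{Short times.} Let $t\omega\le1$, so that $G\sim1$. Contractivity and \eqref{trace} give $|b|\ls1$ and $|b'|\ls\omega$. Hence $|w^f|\ls k^2t\le k^{1/2}$ and $|\partial_zw^f|\ls k^2t^{1/2}\le k^{5/4}$. Moving the time derivative onto $b$ gives $|\partial_tw^f|\ls k^2(1+t\omega)$.

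\emph{The resolvent.} For $\lambda\notin(-\infty,-\nu k^2]$ let $\kappa:=(k^2+\lambda/\nu)^{1/2}$, with positive real part, and let $r:=|\kappa|$. The operator $\mathcal R_\lambda:=(\lambda-\nu\Delta)^{-1}$ is convolution with $e^{-\kappa|z|}/(2\nu\kappa)$. The Laplace transform of $w^f$ is $-\sigma k\tilde b\,\mathcal R_\lambda\Pi$, where the transform of $b$ is
\[
\tilde b=\frac{b(0)+k(\mathcal R_\lambda\hat w_0)_z|_{z=0}}{P(\lambda)},\qquad P(\lambda):=\lambda+\frac{c_0^2\omega^2}{\nu\kappa(\kappa+k)} .
\]
Wherever $\operatorname{Re}\kappa\sim r$, Young's inequality and \eqref{trace} give
\begin{equation}\label{res}
\begin{gathered}
|\mathcal R_\lambda\Pi|\ls kr^{-2},\qquad|\partial_z\mathcal R_\lambda\Pi|\ls kr^{-1},\qquad\norm{\mathcal R_\lambda\Pi}_z\ls k^{1/2}r^{-2},\\
k|(\mathcal R_\lambda\hat w_0)_z|\ls\omega r^{-2}\norm{\hat w_0}_z .
\end{gathered}
\end{equation}
With $\kappa=k^{3/4}\xi$, the equation $P=0$ becomes
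\[
\nu^2\xi(\xi+k^{1/4})^2(\xi-k^{1/4})+c_0^2=0 .
\]
For small $k$, exactly two of its roots have positive real part. They are simple and equal to $(c_0/\nu)^{1/2}e^{\pm i\pi/4}-\frac14k^{1/4}+O(k^{1/2})$. So the zeros of $P$ are
\begin{equation}\label{poles}
\lambda_\pm=-\gamma k^{7/4}\pm i\,(c_0k^{3/2}-\gamma k^{7/4})+O(k^2).
\end{equation}
At these points $\operatorname{Re}\kappa\sim r\sim\omega^{1/2}$, and $P'(\lambda_\pm)\to2$ as $k\to0$.

Let $\mathcal C$ be the contour $\lambda=-\nu k^2/2+\varrho e^{\pm3\pi i/4}$, $\varrho\ge0$. On it $r^2\sim k^2+\varrho\gtrsim|\lambda|$, $\operatorname{Re}\kappa\sim r$, and $|e^{\lambda t}|\le e^{-ctr^2}$. We claim that $|P|\gtrsim r^2+\omega^2r^{-2}$ on $\mathcal C$. If $r\ge Ak$ with $A$ large, the two terms of $P$ have arguments close to $\pm3\pi/4$ and $\mp3\pi/4$, so their real parts add up. If $r\le Ak$, the second term dominates once $k_0$ is small. Therefore
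\begin{equation}\label{btilde}
|\tilde b|\ls\frac{r^2|b(0)|+\omega\norm{\hat w_0}_z}{r^4+\omega^2}\qquad\text{on }\mathcal C .
\end{equation}

\emph{Long times.} Let $t\omega\ge1$. In the inversion formula we move the contour to $\mathcal C$ and collect the residues at $\lambda_\pm$. Observe that
\[
e^{-ctk^{7/4}}+(t\omega)^{-1}e^{-ctk^2}\ls G .
\]
The residues of $\tilde b$ are $O(1)$, and $|\tilde b|\ls1/\omega$ on $\mathcal C$. Hence $|b|\ls G$ and $|b'|\ls(\omega+1/t)G\ls\omega G$.

By \eqref{res}, the transforms to be inverted for $w^f$, $\partial_zw^f$, and $\partial_tw^f$ are $O(k^2r^j|\tilde b|)$, with $j=-2,-1,0$ respectively. The poles contribute $O(k^2\omega^{j/2}G)$. So does the part of \eqref{btilde} containing $b(0)$, because $r^{j+2}/(r^4+\omega^2)\ls\omega^{j/2-1}$. For the part containing $w_0$ we use $k^2/\omega\ls r^{1/2}$. It contributes at most
\[
C\norm{\hat w_0}_z\int_0^\infty e^{-ctr^2}r^{j+1/2}\,d\varrho\ls t^{-5/4-j/2}e^{-c'tk^2}\norm{\hat w_0}_z .
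\]
These are the claimed bounds.

Now let $w_0=0$. By the third bound in \eqref{res}, the poles contribute $O(e^{-ctk^{7/4}})$ to $|\hat Y|$, and $\mathcal C$ contributes $O((t\omega)^{-1}e^{-ctk^2})$. So $|\hat Y|\ls G$. In the limit considered in the lemma $t\omega\to\infty$, and only the poles remain. The operator $\lambda_\pm\mathcal R_{\lambda_\pm}$ is an approximate identity of width $k^{-3/4}$, while $\Pi$ varies on the scale $k^{-1}$. Thus $\norm{\lambda_\pm\mathcal R_{\lambda_\pm}\Pi-\Pi}_z=o(k^{1/2})$, and
\[
b=b(0)\operatorname{Re}e^{\lambda_+t}+o(1),\qquad\hat w=-\frac{\sigma k\,b(0)}{c_0\omega}\,\Pi\,\operatorname{Im}e^{\lambda_+t}+o(1)\quad\text{in }L^2(dz).
\]
Since $\sigma^2k^2\norm\Pi_z^2=\sigma c_0^2\omega^2$, we get $|\hat Y|=|e^{\lambda_+t}|+o(1)$. The lemma follows from \eqref{poles} and $tk^2\to0$.
\end{proof}

\section{Existence of weak solutions}
\begin{proposition}\label{p:ex}
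For every divergence-free $u_0\in L^2(\R^3)$ and every $\psi_0\in H^1(\R^3)$ there is a weak solution of \eqref{H}.
\end{proposition}
\begin{proof}
We follow Leray's construction \cite{L}. Let $J$ be convolution with a nonnegative even mollifier supported in $B_\epsilon$, $\epsilon\le1$. Consider
\[
\partial_tu+Ju\cdot\nabla u-\nu\Delta u+\nabla p=J(\mu\nabla\phi),\qquad\dv u=0,\qquad\partial_t\phi+Ju\cdot\nabla\phi=m\Delta\mu .
\]
Write the force as in \eqref{force}. The map $\psi\mapsto W'(\phi)-W'(v)$ is locally Lipschitz from $H^1$ to $L^2$. A contraction argument with the semigroups $e^{\nu t\Delta}$ and $e^{-mt\Delta^2}$ therefore gives a local solution $(u,\psi)\in C([0,T];L^2\times H^1)$. Maximal $L^2$ regularity gives $u\in L^2H^1$ and $\psi\in L^2H^2$. Hence $W'(\phi)-W'(v)\in L^2H^1$, and so $\psi\in L^2H^3$. This justifies \eqref{EI} with equality. The proof of Lemma~\ref{l:crude} and \eqref{hH} bound $\norm\psi_{H^1}$, so the solution is global.

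On each interval $[0,T]$ the following bounds are uniform in $\epsilon$:
\begin{gather*}
u\in L^\infty L^2\cap L^2H^1,\qquad\psi\in L^\infty H^1\cap L^2H^2,\qquad\mu,\,q\in L^2H^1,\\
\partial_t\psi\in L^2H^{-1},\qquad\partial_tu\in L^{4/3}H^{-1},\qquad p\in L^1L^2 .
\end{gather*}
Here we used \eqref{muL2} for $\mu$. For $p$ we used \eqref{force} and the $L^2$ boundedness of the Riesz transforms.

Let $\chi$ be a smooth cutoff at scale $R\ge1$ that vanishes on $B_R$ and equals $1$ outside $B_{2R}$. From $\partial_t\frac12|q|^2=\dv(q\,\partial_t\psi)+\mu\,\partial_t\psi$ we obtain
\begin{align*}
\frac d{dt}\int\chi\,\frac{|u|^2+|q|^2}2\le{}&\int\nabla\chi\cdot\Big(\tfrac12|u|^2Ju+pu-\tfrac\nu2\nabla|u|^2-q\,\partial_t\psi-m\mu\nabla\mu\Big)\\
&+\int\big(J(\chi u)-\chi Ju\big)\cdot\mu\nabla\phi .
\end{align*}
Since $|J(\chi u)-\chi Ju|\ls R^{-1}J|u|$, the time integral of the right-hand side is at most $C_T/R$. So the energy outside $B_{2R}$ is small uniformly in $\epsilon$.

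By the Aubin-Lions lemma, a subsequence of $(u,\psi)$ converges in $L^2_{loc}(L^2_{loc}\times H^1_{loc})$, and weakly in $L^2\times H^1$ at every time. The limit solves \eqref{H}. By the tail estimate, the energies converge at almost every time along a further subsequence. Lower semicontinuity then gives \eqref{EI}.
\end{proof}

\end{document}
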